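\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}

\title{Bounds for the degree\\
and for the number of topological types\\
of real algebraic knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study knots and links formed by the real points of nonsingular algebraic
curves in $\RP^3$. We prove that every knot with $n$ crossings is realized in
degree $O(n^{2/3})$, and that this order is optimal. The logarithm of the
number of types of degree at most $d$ lies between $cd^{3/2}$ and
$Cd^{3/2}\log d$; for plane curves the exponent is~$2$. The upper bound comes
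from an equipped planar graph that determines an algebraic link modulo split
unknots. The construction packs any knot with $n$ crossings into a lattice
cube of volume $O(n)$. In particular, ropelength is at most linear in the
crossing number.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $Y\subset\CP^3$ be a nonsingular curve defined over $\R$, possibly
reducible. Its real points form a disjoint union of smooth circles in $\RP^3$.

\begin{definition}\rm
This union is a \emph{real algebraic link}, and the degree of $Y$ is its
\emph{degree}. A link with one component is a \emph{knot}. Two links have the
same \emph{type} if a homeomorphism of $\RP^3$ carries one to the other.
\end{definition}

We regard a classical link as lying in an affine chart $\R^3\subset\RP^3$.
The preimage of a classical knot in $S^3$ consists of two copies of it. Hence
its type determines it up to mirror image.

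All constants below, including those implied by $O(\cdot)$, are absolute.

\subsection{Hilbert's problem for space curves}

The first part of Hilbert's 16th problem asks which topological types occur
in a given degree. For plane curves, Orevkov and Kharlamov~\cite{OK} showed
that the logarithm of the number of types has order $d^2$. Space curves have
been classified in low degrees by Bj\"orklund~\cite{Bj} and by Mikhalkin and
Orevkov~\cite{MO}. We consider two asymptotic questions. How many types of
links occur in degree $d$? What degree is needed to realize all knots with
$n$ crossings?

A generic projection of a curve of degree $d$ has $O(d^2)$ crossings.
Counting diagrams, as in~\cite{We}, bounds the number of types by
$e^{O(d^2)}$. It also shows that degree of order $\sqrt n$ is sometimes
necessary. In the other direction, there are several algebraic constructions
of arbitrary knots~\cite{Sh,KP,BD}. The general degree bounds known to us are
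at least linear in $n$. We show that neither estimate gives the true order.

\subsection{Main results}

\begin{theorem}\label{degree}
Let $D(n)$ be the least $d$ such that every knot with at most $n$ crossings
has the type of a real algebraic knot of degree at most $d$. There are
$c,C>0$ such that, for $n\ge3$,
\[
cn^{2/3}\le D(n)\le Cn^{2/3}.
\]
The upper bound is achieved by irreducible curves. It also holds for every
link having a connected diagram with $n$ crossings.
\end{theorem}

\begin{theorem}\label{count}
Let $K(d)$ and $M(d)$ be the numbers of types of real algebraic knots and of
real algebraic links of degree at most $d$. There are $c,C>0$ such that, for
$d\ge2$,
\[
cd^{3/2}\le\log K(d)\le\log M(d)\le Cd^{3/2}\log d.
\]
\end{theorem}

Theorem~\ref{count} determines the exponent of growth. We do not decide
whether the factor $\log d$ can be removed.

The constructive halves of both Theorems rest on the following statement. A
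\emph{lattice link} is a link made of unit edges of $\Z^3$.

\begin{theorem}\label{cube}
A link having a connected diagram with $n\ge1$ crossings is isotopic to a
lattice link in a cube with side $O(n^{1/3})$.
\end{theorem}

Recall that the \emph{ropelength} of a link is the least length of a
representative with an embedded normal tube of radius one.

\begin{corollary}\label{rope}
The ropelength of a nontrivial knot, or of a nontrivial non-split link, is at
most a constant times its crossing number.
\end{corollary}
\begin{proof}
The cube contains $O(n)$ lattice points, so the lattice link has length
$O(n)$. Dilate it by a fixed factor and round its corners.
\end{proof}

This settles the question of a linear upper bound for ropelength. The best
earlier bound known to us is $O(n\log^5n)$, due to Diao, Ernst, Por and
Ziegler~\cite{DEPZ}. The linear order is optimal, since Diao~\cite{Di} proved
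a linear lower bound for alternating knots.

\begin{proof}[Proof of Theorem~\ref{degree}]
By Proposition~\ref{approx} below, a lattice link in a cube with side $N$ is
realized by an irreducible curve of degree $O(N^2)$. Together with
Theorem~\ref{cube}, this gives the upper bound. The connected sum of
$k=\lfloor n/3\rfloor$ trefoils has at most $n$ crossings. By
Proposition~\ref{trefoils}, it occurs in degree $d$ only if $k=O(d^{3/2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{count}]
The number of knots with at most $n$ crossings grows at least exponentially
in $n$~\cite{ES}. So the lower bound for large $d$ follows from
Theorem~\ref{degree}. For small $d$ it is enough to note that a line and a
circle have different types. The upper bound is Proposition~\ref{upper}.
\end{proof}

Our upper bound follows the plan by which Fedorov~\cite{Fe} counted phase
portraits of polynomial vector fields. He discards the nests of limit cycles,
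bounds what remains by applying Bezout's theorem to points of tangency, and
encodes it by an equipped planar graph. Here we discard split unknots. There
can be about $d^2/2$ of them, but the rest of the link is described by a
graph of size $O(d^{3/2})$ on an auxiliary surface. Placing a curve on a
surface of low degree is a classical device; see~\cite{Ko} for the exponent
$3/2$ that it produces in incidence geometry.

Planar separators were applied to ropelength in~\cite{DEPZ}. Our induction on
boxes is modelled on the circuit layouts of Leiserson~\cite{Le} and
Valiant~\cite{Va}, and we alternate the weights of separators as
in~\cite{KMS}. The additional ingredient is a way to handle $b$ parallel
strands in a space of diameter $O(\sqrt b)$ without changing the knot type.
Quantitative polynomial approximation was used for hypersurfaces by Lerario
and Stecconi~\cite{LS}.

Section~\ref{surface} introduces the auxiliary surface and treats sums of
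trefoils. Section~\ref{structure} constructs and counts the graphs.
Theorem~\ref{cube} is proved in Section~\ref{lattice}, and
Section~\ref{curves} turns lattice links into algebraic curves. A statement
about cell decompositions is postponed to the Appendix.

\section{The auxiliary surface}\label{surface}

Let $L$ be the real part of a nonsingular curve $Y$ of degree at most $d$,
where $d\ge2$. Put $s=\lceil\sqrt{6d}\,\rceil$. Both $s^3$ and $sd$ are
$O(d^{3/2})$.

\subsection{Points of tangency}

A form of degree $s$ vanishes on an irreducible curve of degree $e$ once it
vanishes at $se+1$ of its points. Since $\binom{s+3}3>(s+1)d$, some nonzero
real form of degree $s$ vanishes on $Y$. Let $F$ be its squarefree part.
After a real projective transformation, $F(0,0,0,1)\ne0$. Define subsets of
$\RP^3$ by
\[
X=\{F=0\},\qquad
\Sigma=X\cap\Bigl\{x_0\frac{\partial F}{\partial x_3}=0\Bigr\},\qquad
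X^\circ=X\setminus\Sigma.
\]
Thus $\Sigma$ consists of the points of $X$ that are singular, or have a
vertical tangent plane, or lie at infinity. Write $f(x,y,z)=F(1,x,y,z)$.

\begin{lemma}\label{bezout}
\begin{enumerate}
\item $\dim\Sigma\le1$, and $X^\circ$ is a smooth two-sided surface in $\R^3$
without compact components.
\item The Betti numbers of $\Sigma$ and of $X^\circ$ are $O(s^3)$.
\item $L$ is a disjoint union of two links $L_\Sigma$ and $L^\circ$, where
$L_\Sigma\subset\Sigma$ and $L^\circ$ meets $\Sigma$ in at most $sd$ points.
\end{enumerate}
\end{lemma}
\begin{proof}
The form $F$ is squarefree, and all its irreducible factors involve $x_3$.
So it is coprime to $x_0\,\partial F/\partial x_3$, and $\dim\Sigma\le1$. The
projection of $X^\circ=\{f=0,\ f_z\ne0\}$ to the $(x,y)$-plane is a local
diffeomorphism. This proves 1).

Statement 2) is the Oleinik--Petrovsky--Thom--Milnor bound in dimension three
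(see~\cite{Mi} and~\cite{BPR}, Chapter~7).

The irreducible components of $Y$ are disjoint. Let $L_\Sigma$ be the real
part of those on which $x_0\,\partial F/\partial x_3$ vanishes identically.
Bezout's theorem for the other components gives 3).
\end{proof}

\subsection{Sums of trefoils}

\begin{proposition}\label{trefoils}
If $L$ has the type of the connected sum of $k$ trefoils, then
$k=O(d^{3/2})$.
\end{proposition}
\begin{proof}
Put $W=\RP^3\setminus L$. Its fundamental group is the free product of the
classical knot group and $\Z/2$. Let $\mathcal E$ be the rank one local
system over $\mathbb F_3$ on which the meridians act by $-1$ and $\Z/2$ acts
trivially. The Alexander module of the knot is
$(\Z[t^{\pm1}]/(t^2-t+1))^k$, and the knot group is a retract of $\pi_1(W)$.
Substituting $t=-1$ and using Poincar\'e duality, we get
\[
\dim H^2_c(W;\mathcal E)=\dim H_1(W;\mathcal E)\ge k.
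\]
The dimension of $H_c^2$ is subadditive under a decomposition into a closed
set and its complement. We split $W$ into three parts.

The part $\Sigma\setminus L$ has dimension at most one and contributes
nothing.

The second part is the surface $(X^\circ\setminus L)\sqcup\{x_0=0,\ F\ne0\}$.
Each of its components contributes at most one. The part at infinity has
$O(s^2)$ components. The knot meets $X^\circ$ in at most $sd$ proper arcs or
in one circle. Hence $X^\circ\setminus L$ has at most $O(s^3)+sd$ components.

The last part is $U=\{f\ne0\}\subset\R^3$. For generic $v\in\R^3$, the
function
\[
p\mapsto|p|^2+\langle v,p\rangle-\log f(p)^2
\]
is a Morse function on $U$, proper and bounded below. Its critical points are
nondegenerate solutions of $(2p+v)f=2\nabla f$. By Bezout's theorem there are
at most $(s+1)^3$ of them. Therefore
$\dim H_c^2(U;\mathcal E)=\dim H_1(U;\mathcal E)\le(s+1)^3$.

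Adding up, we obtain $k=O(s^3+sd)$.
\end{proof}

\section{The structure of algebraic links}\label{structure}

A cell decomposition is \emph{regular} if every closed cell is an embedded
ball whose boundary is a union of cells. The next statement is proved in the
Appendix.

\begin{proposition}\label{cells}
Consider any finite set of forms $F$ as in Section~\ref{surface}. To each of
them one can assign a regular semialgebraic cell decomposition of $\RP^3$,
with $X$ and $\Sigma$ as subcomplexes, so that:
\begin{enumerate}
\item there are $s^{O(1)}$ cells, and the zero set of any form of degree $e$
meets each cell in $(s+e)^{O(1)}$ connected components;
\item the triples $(\RP^3,X,\Sigma)$ fall into $s^{O(s^3)}$ classes under
homeomorphisms taking cells to cells.
\end{enumerate}
\end{proposition}

Fix one class and identify the cells of all its members. The choices in the
next subsection are made once for the whole class.

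\subsection{Polygons}

Every edge of $X$ outside $\Sigma$ borders exactly two $2$-cells of $X$. In
each component of $X^\circ$, choose a spanning tree of the dual graph, and
glue the closed $2$-cells along the corresponding edges. This gives a closed
disc, which we call a \emph{polygon}. It maps onto the closure of the
component, injectively on its interior. Let $\Gamma\supset\Sigma$ be the
complement in $X$ of the interiors of the polygons. It is a graph.

The image of the boundary of each polygon meets $\Sigma$, because $X^\circ$
has no compact component. So there is a set $T$ of edges of $\Gamma$ joining
each vertex outside $\Sigma$ to $\Sigma$ by a unique path. Let $E$ be the set
of edges of $\Gamma$ that belong neither to $\Sigma$ nor to $T$. (This is the
usual tree--cotree decomposition.) The number of edges in $T$ equals the
number of vertices outside $\Sigma$. Hence
$\chi(X^\circ)=b_0(X^\circ)-|E|$, that is,
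\begin{equation}\label{E}
|E|=b_1(X^\circ)=O(s^3).
\end{equation}

\subsection{Reduced links}

\begin{lemma}\label{extend}
An isotopy $h_t$ of $X$, fixed on $\Sigma$, does not change the type of a
link contained in $X$.
\end{lemma}
\begin{proof}
Choose a collar $X^\circ\times[-1,1]$, closed in $\RP^3\setminus\Sigma$,
whose fibre over $p$ is shorter than half the distance from $p$ to $\Sigma$.
Send $(p,\tau)$ to $(h_{1-|\tau|}(p),\tau)$ and fix all other points. This
bijection extends $h_1$. It is continuous along $\Sigma$ by the choice of the
collar, so it is a homeomorphism.
\end{proof}

A component of a link is a \emph{split unknot} if it bounds a tame disc
disjoint from the other components. The type of the link is then determined
by the type of the remaining link.

\begin{definition}\rm
A link $L_\Sigma\cup L^\circ\subset X$ is \emph{reduced} if:
\begin{enumerate}
\item outside $\Sigma$ it meets $\Gamma$ only at interior points of edges
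from $E$, and transversally;
\item in each polygon $L^\circ$ consists of \emph{chords}, that is, of arcs
with disjoint interiors, each joining two distinct boundary points;
\item no chord has both ends inside one side lying over an edge from $E$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{reduce}
Isotopies of $X$ fixed on $\Sigma$, and deletion of $d^{O(1)}$ split unknots,
turn $L$ into a reduced link with $d^{O(1)}$ chords.
\end{lemma}
\begin{proof}
Triangulate $\RP^3$ compatibly with $L$ and with the cells. All modifications
will be piecewise linear.

The curve $Y$ is cut out, as a set, by forms of degree $d$. So $L$ is the
zero set of one form of degree $2d$. By Proposition~\ref{cells}, it meets
each cell in $d^{O(1)}$ components; in particular, $L$ has $d^{O(1)}$
components. Perturb $L$ so that outside $\Sigma$ it avoids the vertices and
is transversal to the edges. A component of its intersection with an open
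edge leaves at most one crossing. A vertex leaves at most as many crossings
as its valence. Thus there are $d^{O(1)}$ crossings.

Now remove each crossing with $T$ by pushing the strand away from $\Sigma$,
around the subtree lying beyond this crossing. The resulting fingers are
nested, and each crosses any edge from $E$ at most twice. This gives 1),
still with $d^{O(1)}$ crossings.

Suppose that a polygon contains a closed curve of $L^\circ$, or an arc whose
two ends coincide. An innermost such curve bounds a disc embedded in $X$ with
interior disjoint from the link. We delete this split unknot. If there is no
such curve but 3) fails, we push an innermost offending chord across the
edge. This removes two crossings. After finitely many such operations the
link is reduced.
\end{proof}

\subsection{The equipped graph}

Take a reduced link. A \emph{port} is either an open side of a polygon lying
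over an edge from $E$, or an end of a chord lying over $\Sigma$. We give each
port a \emph{name}. A side or a corner of a polygon is its own name. Any
other port lies inside a side over an edge of $\Sigma$. Its name consists of
this side and of its ordinal number among the points of $L^\circ$ on that
edge. The names range over a fixed set of size $d^{O(1)}$.

\begin{definition}\rm
The vertices of the \emph{equipped graph} are the ports, equipped with their
names. Two ports are adjacent if some chord joins them. The edge is equipped
with the number of such chords.
\end{definition}

\begin{lemma}\label{complete}
Within our class, the subcomplex $L_\Sigma$ and the equipped graph determine
the type of a reduced link.
\end{lemma}
\begin{proof}
Consider two links with the same data. They contain the same vertices and
edges of $\Gamma$, and have equally many points on every other edge. Match
these points by a homeomorphism of the $1$-skeleta, and extend it over the
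other cells by coning. Now both links lie on the same $X$ and have the same
intersection with $\Gamma$.

Chords do not cross and do not return to their port. Hence the order of the
chords along a port is forced by the cyclic order of their destinations. So
in each polygon the two systems of chords have the same pairs of ends. By the
Schoenflies theorem and the Alexander trick, they are isotopic relative to
the boundary. Apply Lemma~\ref{extend}.
\end{proof}

\begin{proposition}\label{upper}
$\log M(d)=O(d^{3/2}\log d)$.
\end{proposition}
\begin{proof}
Take any finite collection of algebraic links of degree at most $d$ and of
distinct types. Apply Proposition~\ref{cells} to their auxiliary surfaces.
There are $s^{O(s^3)}$ classes; consider one of them.

The subcomplex $L_\Sigma$ is a mod~$2$ cycle in the graph $\Sigma$, so it has
$2^{O(s^3)}$ possible values. The number of deleted unknots has $d^{O(1)}$
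possible values.

By~(\ref{E}) and Lemma~\ref{bezout}, the number of ports is at most
$2|E|+2sd=O(d^{3/2})$. The equipped graph is simple and planar, so it has
$O(d^{3/2})$ edges. Each edge is specified by two names and a multiplicity,
that is, in $d^{O(1)}$ ways. Thus there are $d^{O(d^{3/2})}$ equipped graphs.
By Lemmas~\ref{reduce} and~\ref{complete}, the product of these four numbers
bounds the size of the collection.
\end{proof}

\section{Links in the cubic lattice}\label{lattice}

In this section a \emph{tangle} lies in a half-space $z\le z_0$, and its ends
lie on the line $x=0$ of the boundary plane. The ends are numbered by
increasing $y$ and may slide along this line. We shall use three
\emph{cabled operations}:
\begin{itemize}
\item crossing two adjacent intervals of ends, with either sign;
\item joining two adjacent intervals of equal length by nested caps;
\item inserting a family of nested cups.
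\end{itemize}

\subsection{Arrays}

Call a list of distinct points $p_i=(x_i,y_i)$, $1\le i\le b$,
\emph{ordered} if $y_1\le\dots\le y_b$. During the straight-line motion from
such a list to the list $q_i=(0,i)$, the ordinates are strictly increasing at
all positive times. Thus the set of ordered lists is star-shaped. We use this
motion to regard a tangle with an ordered list of ends as an ordinary tangle.
\emph{A motion of the ends through ordered lists does not change the tangle.}

\begin{definition}\rm
A \emph{$w$-array} is an ordered list contained in a $w\times w$ square of
points of $\Z^2$, in which $x$ increases along each row. Here a \emph{row}
consists of the points with a given $y$.
\end{definition}

In one \emph{step}, some ends move along pairwise disjoint lattice paths in
their horizontal plane, avoiding the other ends, and then all ends rise by
one. We may also join two ends by such a path, or create a pair of ends in
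this way.

\begin{lemma}\label{arrays}
\begin{enumerate}
\item Any two $w$-arrays of the same length are connected by $O(w)$ steps
through ordered lists.
\item A cabled operation with at most $w^2$ ends before and after it can be
performed in $O(w)$ steps, starting and finishing with a $w$-array.
\end{enumerate}
These steps take place over a square with side $O(w)$, except for a
translation in 1). A translation along an axis takes place in a strip of
width $O(w)$, whatever the distance.
\end{lemma}
\begin{proof}
We have two basic moves, and their reverses. First, a row can be shifted in
the $y$-direction in one step, as long as it meets no other row. A final
segment of a row can be shifted likewise towards larger $y$. Second, the
points of all rows can slide along their rows to any new positions with the
same left-to-right order. This takes $w$ steps, with one point of each row
moving per step. Move first the points that go right, beginning with the
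rightmost, and then those that go left, beginning with the leftmost. Both
moves keep the list ordered, and together they give translations.

1) Each array partitions $\{1,\dots,b\}$ into at most $w$ intervals, its
rows. The common refinement of the two partitions has at most $2w$ intervals.
In either array, move each of these intervals to a separate line, beginning
with the last, and align them on the left. Both arrays become translates of
the same $2w$-array.

2) Let $I$ and $I'$ be the two intervals. By 1), after enlarging $w$ by a
constant factor, we may assume that they consist of whole rows. For a
crossing, shift $I$ in the positive or negative $x$-direction until it is
clear of the other points. Exchange the positions of $I$ and $I'$ in the
$y$-direction, row by row, and shift $I$ back. Each interval stays ordered,
so this is the cabled crossing.

For caps, arrange that the partitions of $I$ and $I'$ into rows are mirror
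images of each other. Leave a free line after each row of $I'$. Now reverse
all rows of $I'$ simultaneously. If a row occupies $(1,y),\dots,(r,y)$, move
$(j,y)$ through $(j,y+1)$ to $(-j,y+1)$, for $j=r,\dots,1$ in turn. The list
stays ordered. After sliding along the rows, any two points to be joined have
the same abscissa.

Join the two innermost rows by segments parallel to the $y$-axis. At the next
step join the next two rows, and so on. To identify the result, add
$\varepsilon i$ to the ordinate of the $i$-th strand, and slightly raise the
outer caps at each level. The projection of the caps to the $(y,z)$-plane is
then nested and has no crossings, as required.

Cups are obtained by reversing this procedure. In each case we finish by
applying 1).
\end{proof}

\subsection{Pieces and their models}

\begin{definition}\rm
A \emph{piece} is an oriented sphere with holes $R$, carrying a tangle
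diagram with no crossing-free closed curve. If the diagram has $m$ crossings
and $b$ ends on $\partial R$, the \emph{weight} of the piece is
\[
\mu=1+m+b^{7/4}.
\]
\end{definition}

Embed $R$ properly in the half-space $z\le0$ so that near the plane $z=0$ it
consists of vertical cylinders over the boundaries of disjoint rectangles
$[-1,0]\times[y_j,y_j']$. We require that the positive normal point out of
the rectangles, and that all ends lie on the sides $x=0$. Push each overpass
in the direction of the positive normal. Any tangle obtained in this way is a
\emph{model} of $R$. Models exist: realize $R$ as the boundary of a thickened
tree.

A piece may have many models, and any of them will serve. Indeed, if $R$ has
no holes, then every model is the link given by the diagram, because every
smooth sphere in $S^3$ is standard (Alexander's theorem).

We say that $R$ \emph{fits} into a box with given dimensions if such a box
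contains a lattice tangle representing a model of $R$, whose ends form a
$\lceil\sqrt b\,\rceil$-array on the top face.

\begin{lemma}\label{cut}
A piece $R$ of weight $\mu$ with at most $7$ holes can be cut, along $O(1)$
arcs and circles, into pieces $R_1,\dots,R_8$ with at most $7$ holes each.
They have $O(\mu^{4/7})$ ends in total, and their weights satisfy
\[
\mu_i\le\tfrac23\mu+O(\mu^{13/14}),\qquad
\sum\mu_i\le\mu+O(\mu^{13/14}).
\]
\end{lemma}
\begin{proof}
We use Miller's theorem~\cite{Ml}: a triangulation of the sphere with $v$
vertices, carrying nonnegative masses, has a simple cycle with $O(\sqrt v)$
vertices such that each of its open sides carries at most $2/3$ of the mass.

Collapse each hole to a vertex, and put two new vertices on every edge of the
diagram. Each end is represented by the new vertex next to it. We get a
simple plane graph with $O(\mu)$ vertices. Complete it to a triangulation and
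take Miller's cycle. Push the cycle slightly to one side, keeping it fixed at
the holes through which it passes. All other vertices have valence at most
four in the diagram. So the new curve crosses the diagram in $O(\sqrt\mu)$
points.

This curve cuts $R$ into two pieces, along one circle or along at most as
many arcs as there are holes. Each piece has the holes lying strictly on its
side, and one more.

Make this cut with unit masses on the crossings. Then cut both pieces with
masses on the ends, and finally cut all four with masses on the holes. The
numbers of holes after the three rounds are at most $8$, $9$ and
$\frac23\cdot9+1=7$. The numbers of crossings and ends satisfy
\begin{align*}
\sum m_i&=m,& m_i&\le\tfrac23m+O(\sqrt\mu),\\
\sum b_i&\le b+O(\sqrt\mu),& b_i&\le\tfrac23b+O(\sqrt\mu).
\end{align*}
We have $b\le\mu^{4/7}$ and $\sum b_i^{7/4}\le(\sum b_i)^{7/4}$. Finally, for
$0\le\beta\le\mu^{4/7}$ the Mean Value Theorem gives
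$(\beta+O(\sqrt\mu))^{7/4}\le\beta^{7/4}+O(\mu^{3/7+1/2})$. The inequalities
for the weights follow.
\end{proof}

\begin{lemma}\label{glue}
In Lemma~\ref{cut}, suppose that each $R_i$ fits into a box whose dimension
along one fixed coordinate axis is $l_i$, and whose dimensions along the
other two are $a'$ and $a''$. Then $R$ fits into the box with corresponding
dimensions
\[
t+\sum l_i,\quad a'+t,\quad a''+t,\qquad\text{where }t=O(\mu^{2/7}).
\]
\end{lemma}
\begin{proof}
All arrays below are $w$-arrays with $w=O(\mu^{2/7})$.

\emph{Step 1.} Put the eight boxes in a row, with gaps and margins of width
$O(w)$. Using translations and vertical segments, lead the eight arrays
through disjoint channels to a common plane above the boxes. There, place
them one after another in the $y$-direction. Each tangle separately is
unchanged. Each box with its channel is a ball meeting the plane in a square,
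and these balls are disjoint. Hence we have obtained the eight models
standing side by side.

\emph{Step 2.} The cuts and $\partial R$ form a graph with $O(1)$ edges,
transversal to the diagram. Let $J$ be a thin neighbourhood of this graph in
$R$. Its complement consists of copies of the $R_i$. The surface $J$ has
genus zero and $O(1)$ boundary circles. The diagram meets $J$ in $O(1)$
\emph{bands} of parallel arcs, one across each edge of the graph. The model
of $R_i$ specifies a first end on each of its boundary circles. After
splitting $O(1)$ bands lengthwise, no band runs past the place between the
last and the first end.

Embed $J$ in a horizontal slab above the models, each component as the
boundary of a thickened tree. Attach it at the bottom to the boundaries of
the $R_i$, and put $\partial R$ on the top plane in standard position. The
union is an embedded copy of $R$, and it defines a model of $R$.

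The bands form a ribbon tangle in the slab. At all their ends the positive
normal points in the positive $x$-direction. Such a ribbon tangle is isotopic
to one given by a diagram in the $(y,z)$-plane with the blackboard framing
(\cite{Tu}, Chapter~I, \S2). Thus it is a composition of crossings, caps and
cups. The surface $J$, with its bands and the linear order of their lower
ends, has only $O(1)$ topological types. Fix an embedding and a diagram for
each type.

It follows that a model of $R$ is obtained from the result of Step~1 by
$O(1)$ cabled operations, with $O(\mu^{4/7})$ ends at every stage. By
Lemma~\ref{arrays}, they can be performed in a cube with side $O(w)$.
\end{proof}

\subsection{Proof of Theorem~\ref{cube}}

Put $\varphi(\mu)=2-\mu^{-1/100}$. We prove the following for a suitable
constant $\kappa\ge1$.

\medskip
\emph{A piece of weight $\mu$ with at most $7$ holes fits into every box with
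all sides at least $\kappa\mu^{3/10}$ and with volume at least
$\kappa^3\mu\varphi(\mu)$.}
\medskip

We use induction on the weight, whose values form a discrete set. The
inductive step will work for $\mu>\mu_0$, where $\mu_0$ does not depend on
$\kappa$. Up to homeomorphism, there are finitely many pieces with at most
$7$ holes and weight at most $\mu_0$. Choose $\kappa$ so that they all fit
into a cube with side~$\kappa$.

Let $\mu>\mu_0$, and cut the piece by Lemma~\ref{cut}. For large $\mu_0$ we
have $\mu_i\le\frac34\mu$. Let $a$ be the longest side of the given box, and
let $a',a''$ be the others. Let $t$ be as in Lemma~\ref{glue}. Since
$\frac3{10}-\frac27=\frac1{70}$, the ratio of $t$ to any side is
$O(\mu^{-1/70})$. Since $a\ge\kappa\mu^{1/3}$, we also have
$\kappa\mu^{3/10}\le a\mu^{-1/30}$. Set
\[
l_i=\frac{\kappa^3\mu_i\varphi(\mu_i)}{(a'-t)(a''-t)}+\kappa\mu^{3/10}.
\]
For large $\mu_0$, both $a'-t$ and $a''-t$ exceed
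$\kappa(\frac34\mu)^{3/10}$. By induction, $R_i$ fits into the box with
dimensions $l_i$, $a'-t$, $a''-t$. Moreover,
\[
\frac{t+\sum l_i}{a}\le
\frac{\varphi(\frac34\mu)}{\varphi(\mu)}+O(\mu^{-1/70})
\le1-\frac{(4/3)^{1/100}-1}{2}\,\mu^{-1/100}+O(\mu^{-1/70}).
\]
The implied constants do not depend on $\kappa$. So the right side is less
than one for large $\mu_0$, and Lemma~\ref{glue} completes the step.

A connected diagram with $n\ge1$ crossings is a piece without holes, of
weight $n+1$. It fits into a cube with side $\kappa(2n+2)^{1/3}$.
\hfill$\square$

\section{From lattice links to algebraic curves}\label{curves}

\begin{proposition}\label{approx}
A lattice link $L\subset[0,N]^3$, where $N\ge1$ is an integer, is isotopic in
$\RP^3$ to the real part of a nonsingular irreducible curve of degree
$O(N^2)$.
\end{proposition}

We shall present $L$ as the locus where a $2\times3$ matrix drops rank. This
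needs only a spanning surface modulo $2$, whose local complexity in the
lattice is automatically bounded.

\subsection{A smooth matrix}

In the space of nonzero real $2\times3$ matrices, let $Z$ and $V$ be the sets
of matrices of rank one and two. The set $Z$ is a connected closed
submanifold of codimension two. The set $V$ is homotopy equivalent to
$SO(3)$. Thus $\pi_2(V)=0$ and $\pi_1(V)=\Z/2$. The generator is the meridian
of $Z$,
\[
\begin{pmatrix}1&0&0\\0&\cos\theta&\sin\theta\end{pmatrix},
\qquad0\le\theta\le2\pi.
\]
The map $A\mapsto-A\,\mathrm{diag}(-1,-1,1)$ comes from the connected group
$SO(2)\times SO(3)$. It fixes the matrix unit $E_{11}$ and reverses the
orientation of the normal plane to $Z$ there, which has coordinates
$a_{22},a_{23}$. Hence \emph{the space of normal frames of $Z$ is connected.}

Consider the \emph{dual} cubes, that is, the unit cubes centred at the points
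of~$\Z^3$.

\begin{lemma}\label{matrix}
There is a smooth nowhere zero matrix function $A$ on $\R^3$, transversal to
$Z$, such that $A^{-1}(Z)$ is $L$ with rounded corners. It equals a fixed
$A_0\in V$ outside $[-1,N+1]^3$. Up to translation, its restrictions to the
dual cubes belong to a finite list independent of $L$ and $N$.
\end{lemma}
\begin{proof}
Choose a mod~$2$ chain $S$ of lattice squares in $[0,N]^3$ with boundary $L$.
We define $A$ near the dual cells in order of increasing dimension.

Near the dual vertices put $A=A_0$. Along a dual edge that pierces $S$, let
$A$ traverse a fixed noncontractible loop in $V$. Along the other dual edges
let it be constant.

The loop on the boundary of a dual square is now noncontractible exactly when
$L$ pierces this square. In that case it is homotopic to a meridian. So we
can extend $A$ with one transversal intersection with $Z$, at the centre, and
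with $A^{-1}(Z)=L$ nearby. In the other case we extend it with values in $V$.

On a dual cube disjoint from $L$, extend $A$ using $\pi_2(V)=0$. Any other
dual cube contains one unknotted arc of $L$. Since the space of normal frames
is connected, $A$ extends to a tube around this arc, transversally to $Z$ and
with the arc as the preimage of $Z$. The rest of the cube is a solid torus.
The boundary of its meridian disc runs once along the tube. Adding a full
turn to the frames along the arc changes the class of this boundary in
$\pi_1(V)$ by the generator. So we may assume that the class is trivial. Then
$A$ extends, with values in $V$, over the disc and over the remaining ball.

Each choice depends only on the direction of the dual cell and on the set of
its edges that pierce $S$. Make it once for each such pattern, taking the
constant map when this set is empty. This gives the finite list.
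\end{proof}

\subsection{Proof of Proposition~\ref{approx}}

Since the list is finite, there is an absolute $\delta>0$ with the following
property. If $|A'-A|<\delta$ everywhere, and $|\nabla(A'-A)|<\delta$ on
$[-1,N+1]^3$, then $A'$ is nowhere zero and transversal to $Z$, and it takes
values in $V$ outside this cube. The same holds along the segment from $A$ to
$A'$. Hence $(A')^{-1}(Z)$ is isotopic to $L$.

Shrink $\R^3$ by the factor $N+1$, and extend $A$ by $A_0$ to $\RP^3$. We
obtain an even function on $S^3$ with $C^2$-norm $O(N^2)$. Jackson's theorem
with derivatives (\cite{BBL}, applied to a compactly supported extension to
$\R^4$) gives a polynomial matrix $P$ of degree at most $m$ such that
\[
\|P-A\|_{C^j(S^3)}=O\bigl(m^{j-2}\|A\|_{C^2(S^3)}\bigr),\qquad j=0,1.
\]
Take $m=\lambda N$, where $\lambda$ is a large even constant. In the original
lattice coordinates the two errors are $O(\lambda^{-2})$ and
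$O(\lambda^{-1})$, so they are less than $\delta$. Replace $P$ by its even
part, and make it homogeneous of degree $m$ using $\sum x_i^2=1$. The real
locus $\{\mathrm{rank}\,P\le1\}$ is isotopic to $L$, and it remains so after
any small perturbation of $P$.

After such a perturbation, the six entries have no common complex zero. They
define a morphism $\CP^3\to\CP^5$. The locus $Y=\{\mathrm{rank}\,P\le1\}$ is
the preimage of the Segre variety $\CP^1\times\CP^2$, which is smooth, of
codimension two and of degree three. Compose the morphism with a generic real
projective transformation close to the identity. By Kleiman's transversality
theorem~\cite{Kl}, $Y$ becomes a nonsingular curve. Its degree is
$3m^2=O(N^2)$. The Hilbert--Burch resolution
\[
0\to\mathcal O(-3m)^2\to\mathcal O(-2m)^3\to\mathcal I_Y\to0
\]
gives $H^1(\mathcal I_Y)=0$. So $Y$ is connected, and hence irreducible.
\hfill$\square$

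\appendix

\section{Appendix: Proof of Proposition~\ref{cells}}

A \emph{sign set} of a list of real polynomials is a nonempty set obtained by
prescribing the sign ($+$, $-$ or $0$) of each of them. We use three standard
facts (see~\cite{BPR}, Chapters~5, 7 and~11, and~\cite{BCR}, \S9.1).

\textbf{1.} The sign sets of $r$ polynomials of degree at most $e$ in $k$
variables have $(2re)^{O(k)}$ connected components in total.

\textbf{2.} Consider $r$ polynomials of degree at most $e$ in
$(u,y)\in\R^k\times\R^{10}$. Cylindrical elimination of $y$ gives
$(2re)^{O(1)}$ polynomials in $u$, of degree $(2e)^{O(1)}$, with the
following property. Over each connected component of their sign sets, the set
of sign vectors taken by the original polynomials on $\{u\}\times\R^{10}$ is
constant. The exponents do not depend on $k$.

\textbf{3.} (Thom's lemma in several variables.) Let
$\mathcal P_i\subset\R[y_1,\dots,y_i]$, $1\le i\le10$, be finite lists.
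Suppose that the nonzero members of $\mathcal P_i$ have constant leading
coefficients in $y_i$, and that $\mathcal P_i$ is closed under
$\partial/\partial y_i$. Suppose also that, for $i>1$, the list
$\mathcal P_{i-1}$ contains the principal subresultant coefficients of all
pairs from $\mathcal P_i$. Then the sign sets of $\bigcup\mathcal P_i$ are
the cells of a cylindrical decomposition. The closure of a cell is obtained
by relaxing its strict inequalities. The root functions over a cell extend
continuously to its closure.

\subsection{Regularity}

We check by induction on $i$ that the closure of a bounded cell in Fact~3 is
a ball, with the cell as its interior. This is clear for the graph of a root
function. Consider a band $\xi(y)<\eta<\xi'(y)$, and identify the closure of
its base with a unit ball. The set $Q=\{\xi=\xi'\}$ is a closed subset of the
unit sphere. Put
\[
\theta(y)=\min_{q\in Q}\bigl(1-\langle y,q\rangle\bigr),
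\]
or $\theta=1$ if $Q$ is empty. This function is continuous and concave, and
it vanishes exactly on $Q$. The fibrewise affine map is a homeomorphism of
the closed band onto the convex body $0\le\eta\le\theta(y)$. It takes the
open band to the interior.

Thus every compact union of cells is a regular complex. Such a complex is
determined by its incidence relation, as one sees by coning over the cells
one at a time. By Fact~3, this relation is determined by the set of sign
vectors that occur.

\subsection{Dependence on the surface}

We may assume that all the forms have the same degree. Let $u\in\R^k$ be the
vector of coefficients of $F$, so that $k=O(s^3)$. Embed $\RP^3$ in $\R^{10}$
by the functions $x_ix_j/\sum x_l^2$. Begin with the list $\mathcal P_{10}$
consisting of the equations of the image, together with $F^2$ and
$(x_0\,\partial F/\partial x_3)^2$ written as polynomials in $(u,y)$.

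For $i=10,\dots,1$, do the following in each group of forms obtained so far.
Split the group according to which coefficients of the members of
$\mathcal P_i$ vanish; these coefficients are polynomials in $u$. In each new
group, delete the vanishing terms. The group is finite. So one linear change
of $y_1,\dots,y_i$ makes the leading coefficient in $y_i$ of every nonzero
member independent of $y$ and nonzero on the whole group. This change
preserves the properties already arranged for larger~$i$. Add all derivatives
in $y_i$ to $\mathcal P_i$. If $i>1$, let $\mathcal P_{i-1}$ consist of the
principal subresultant coefficients of all pairs.

There are ten stages, so all the lists have length and degree $s^{O(1)}$. By
Fact~1, each stage multiplies the number of groups by at most $s^{O(k)}$. For
each form the lists satisfy the hypotheses of Fact~3. They give a regular
decomposition of $\RP^3$ with $X$ and $\Sigma$ as subcomplexes. Statement 1)
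follows from Fact~1 in ten variables, after adding the square of the given
form of degree $e$ to the list.

Finally, split each group according to the connected components in Fact~2.
There are still $s^{O(k)}$ groups. Within each of them the set of sign
vectors is constant. Hence so is the complex, together with its subcomplexes
$X$ and $\Sigma$. This proves 2).
\hfill$\square$

\begin{thebibliography}{99}

\bibitem{BBL} T.~Bagby, L.~Bos, N.~Levenberg, Multivariate simultaneous
approximation, \emph{Constr. Approx.} \textbf{18} (2002).

\bibitem{BPR} S.~Basu, R.~Pollack, M.-F.~Roy, \emph{Algorithms in Real
Algebraic Geometry}, 2nd ed., Springer, 2006.

\bibitem{Bj} J.~Bj\"orklund, Real algebraic knots of low degree,
arXiv:0905.4186.

\bibitem{BCR} J.~Bochnak, M.~Coste, M.-F.~Roy, \emph{Real Algebraic
Geometry}, Springer, 1998.

\bibitem{BD} B.~Bode, M.~R.~Dennis, Constructing a polynomial whose nodal set
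is any prescribed knot or link, arXiv:1612.06328.

\bibitem{Di} Y.~Diao, The ropelength conjecture of alternating knots,
\emph{Math. Proc. Cambridge Philos. Soc.} \textbf{177} (2024).

\bibitem{DEPZ} Y.~Diao, C.~Ernst, A.~Por, U.~Ziegler, The ropelengths of
knots are almost linear in terms of their crossing numbers, \emph{J. Knot
Theory Ramifications} \textbf{28} (2019).

\bibitem{ES} C.~Ernst, D.~W.~Sumners, The growth of the number of prime
knots, \emph{Math. Proc. Cambridge Philos. Soc.} \textbf{102} (1987).

\bibitem{Fe} R.~M.~Fedorov, Upper bounds for the number of orbital
topological types of planar polynomial vector fields ``modulo limit cycles'',
arXiv preprint, February 2004.

\bibitem{Kl} S.~L.~Kleiman, The transversality of a general translate,
\emph{Compositio Math.} \textbf{28} (1974).

\bibitem{KMS} P.~N.~Klein, S.~Mozes, C.~Sommer, Structured recursive
separator decompositions for planar graphs in linear time, \emph{Proc. STOC},
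2013.

\bibitem{Ko} J.~Koll\'ar, Szemer\'edi--Trotter-type theorems in dimension 3,
\emph{Adv. Math.} \textbf{271} (2015).

\bibitem{KP} P.-V.~Koseleff, D.~Pecker, Chebyshev knots, \emph{J. Knot Theory
Ramifications} \textbf{20} (2011).

\bibitem{Le} C.~E.~Leiserson, Area-efficient graph layouts (for VLSI),
\emph{Proc. FOCS}, 1980.

\bibitem{LS} A.~Lerario, M.~Stecconi, What is the degree of a smooth
hypersurface?, arXiv:2010.14553.

\bibitem{MO} G.~Mikhalkin, S.~Orevkov, Real algebraic knots and links of
small degree, arXiv:1608.03648.

\bibitem{Ml} G.~L.~Miller, Finding small simple cycle separators for
2-connected planar graphs, \emph{J. Comput. System Sci.} \textbf{32} (1986).

\bibitem{Mi} J.~Milnor, On the Betti numbers of real varieties, \emph{Proc.
Amer. Math. Soc.} \textbf{15} (1964).

\bibitem{OK} S.~Yu.~Orevkov, V.~M.~Kharlamov, Asymptotic growth of the number
of classes of real plane algebraic curves when the degree increases,
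arXiv:math/0002213; \emph{J. Math. Sci.} \textbf{113} (2003), 666--674.

\bibitem{Sh} A.~R.~Shastri, Polynomial representations of knots,
\emph{T\^ohoku Math. J.} \textbf{44} (1992).

\bibitem{Tu} V.~G.~Turaev, \emph{Quantum Invariants of Knots and
3-Manifolds}, de Gruyter, 1994.

\bibitem{Va} L.~G.~Valiant, Universality considerations in VLSI circuits,
\emph{IEEE Trans. Comput.} \textbf{30} (1981).

\bibitem{We} D.~J.~A.~Welsh, On the number of knots and links, in
\emph{Sets, Graphs and Num
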